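\documentclass[11pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dv}{div}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\fM}{\mathfrak{M}}
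\newcommand{\fP}{\mathfrak{P}}

\title[Kähler-Einstein moduli spaces of bundles]{Kähler-Einstein moduli spaces of bundles of rank two and three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the moduli spaces of semistable bundles of rank two or three with fixed determinant, over a general curve of genus at least two, are K-stable, with the single exception of $\bbP^3$.
The smooth ones therefore carry Kähler-Einstein metrics.
The same holds over a general hyperelliptic curve.
The proof degenerates the moduli spaces to Fano varieties with a torus action, attached to trivalent graphs, and locates the Duistermaat-Heckman barycenters of this infinite family by symmetry.
\end{abstract}

\maketitle

\section{Introduction}

Does the moduli space of stable vector bundles on a curve carry a Kähler-Einstein metric?
Can a barycenter computation decide the matter, although this space has no holomorphic vector fields?
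We answer both questions positively for bundles of rank two and three over a general curve of any genus.

To state the problem, let $C$ be a smooth complex projective curve of genus $g\geq 2$.
Denote by $M_C(r,d)$ the moduli space of semistable bundles of rank $r$ on $C$ whose determinant is a fixed line bundle of degree $d$.
It is a Fano variety of dimension $(r^2-1)(g-1)$ and Picard number one \cite{DN89}, and it is smooth if $r$ and $d$ are coprime.
In that case, a Kähler form with
\[ \Ric(\omega)=\omega \]
exists if and only if $M_C(r,d)$ is K-polystable \cite{CDS15,Tia15}.

The K-stability of these varieties is a well-known open problem, see \cite[Part~3]{Xu21} and \cite{Zha24}.
For $(r,g)=(2,2)$ the answer is classical: $M_C(2,0)$ is $\bbP^3$, and $M_C(2,1)$ is an intersection of two quadrics in $\bbP^5$, which is Kähler-Einstein by \cite{AGP06}.
In every genus, Hwang \cite{Hwa00} checked a necessary condition for $M_C(2,1)$, namely the stability of the tangent bundle.
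We are not aware of an existence result for any other pair $(r,g)$.

\begin{thm}
\label{thm_main}
Let $r\in\{2,3\}$, $g\geq 2$ and $d\in\bbZ$, with $(r,g)\neq(2,2)$.
For all $C$ in a dense Zariski open subset of $\mathcal{M}_g$, the variety $M_C(r,d)$ is K-stable.
In particular, if $r$ does not divide $d$, it is a Kähler-Einstein Fano manifold.
\end{thm}

The proof gives some control on the open subset.
Call a stable curve of genus $g$ a \emph{bridgeless graph curve} if it has $3g-3$ nodes and none of them disconnects it.
Equivalently, its components are rational, and its dual graph is trivalent and has no bridge.

\begin{thm}
\label{thm_subvar}
Let $r$, $g$ and $d$ be as above.
Let $Z\subset\mathcal{M}_g$ be an irreducible subvariety whose closure in $\overline{\mathcal{M}}_g$ contains a bridgeless graph curve.
Then $M_C(r,d)$ is K-stable for all $C$ in a dense open subset of $Z$.
\end{thm}

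Theorem~\ref{thm_main} is the case $Z=\mathcal{M}_g$.
The hyperelliptic locus gives a family with explicit equations.

\begin{cor}
\label{cor_hyp}
The conclusion of Theorem~\ref{thm_main} holds for a general hyperelliptic curve.
In particular, for every $g\geq 3$, the variety of $(g-2)$-planes in a general intersection of two quadrics in $\bbP^{2g+1}$ is Kähler-Einstein.
\end{cor}

Our starting point is the method of Delcroix in \cite{Del19}.
For an infinite family of Fano manifolds with large symmetry, he reads K-stability off the position of a Duistermaat-Heckman barycenter, using \cite{Del20}, and determines this position uniformly in the parameters.
The variety $M_C(r,d)$ has no continuous symmetry, but it acquires some when $C$ degenerates.
The limits are varieties $X(\Gamma,e)$ with a torus action, indexed by a trivalent graph $\Gamma$ and integers $e$ on its vertices.
Their Duistermaat-Heckman integrals become unmanageable as $g$ grows.
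We never need to compute them, because the group of $\bbZ/r$-valued flows on $\Gamma$ acts on the moment polytope with a single fixed point.

\begin{thm}
\label{thm_graph}
Let $r$ and $g$ be as above, and let $\Gamma$ be a connected trivalent graph of genus $g$ with no bridge.
Then $X(\Gamma,e)$ is a K-polystable Fano variety, and its connected automorphism group is a torus of dimension $(3g-3)(r-1)$.
\end{thm}

In rank two $X(\Gamma,e)$ is toric, and the barycenter alone decides its stability \cite{BB13}.
In rank three the torus action has complexity $2g-2$, and a further estimate is needed.
Theorem~\ref{thm_graph} by itself only gives K-semistability of the nearby moduli spaces.
To reach K-stability, we build the degeneration equivariantly for the $r$-torsion of the Jacobian, which specializes to the flows.

The limit varieties are not new.
In rank two their polytopes go back to Jeffrey and Weitsman \cite{JW92}, and the toric degenerations are studied in \cite{SX10,Man18,BGM22}.
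In higher rank the construction appears in \cite{HJ00} on the symplectic side and in \cite{Man18} on the algebraic side, and the rank three ring was determined by Manon \cite{Man13}.
Twisted curves, which we use to obtain equivariance, were used to degenerate moduli of bundles by Solis \cite{Sol13}.
Our contribution is the stability of the limits and its transfer to smooth curves.

Two parts of the general problem are not settled here.

\begin{quest}
Is $M_C(r,d)$ K-polystable for \emph{every} smooth curve when $r\in\{2,3\}$?
Does Theorem~\ref{thm_main} hold for $r\geq 4$?
\end{quest}

Section~\ref{sec_graph} deals with the varieties $X(\Gamma,e)$ and proves Theorem~\ref{thm_graph}.
Section~\ref{sec_moduli} deals with the moduli spaces and proves Theorem~\ref{thm_subvar} and Corollary~\ref{cor_hyp}.
Both sections begin with the geometric objects, continue with their combinatorial data and those of their divisors, and end with stability.
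Throughout, $r\in\{2,3\}$ and $(r,g)\neq(2,2)$, and Fano varieties are klt.

\section{Fano varieties attached to trivalent graphs}
\label{sec_graph}

\subsection{Description of the varieties}

Let $\Gamma$ be a connected trivalent graph of genus $g$ with no bridge, and let $V$ be its set of vertices.
There is no loop, since the third edge at the vertex of a loop is a bridge.
We write $h\in v$ when the half-edge $h$ is attached to $v$, and $\bar h$ for the other half of the same edge.
Fix integers $e=(e_v)_{v\in V}$ and set
\[ I_v=\Big\{ a=(a_h)_{h\in v}\in(\bbZ/r)^3 \;\Big|\; \sum_{h\in v}a_h=e_v \Big\}. \]
Any two of the three coordinates identify $I_v$ with $(\bbZ/r)^2$.
We introduce a variable $x_{v,a}$ for each $a\in I_v$.

If $r=2$, let $R_v$ be the polynomial ring in these four variables.
If $r=3$, translation by $(1,1,1)$ has three orbits in $I_v$.
Number them arbitrarily, let $P_{v,0}$, $P_{v,1}$, $P_{v,2}$ be the products of the variables in each orbit, and set
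\[ R_v=\bbC[x_{v,a}\mid a\in I_v]/(P_{v,0}+P_{v,1}+P_{v,2}). \]
In both cases let $R=\bigotimes_v R_v$.
Then $Y=\Spec R$ is a normal complete intersection.

A \emph{weight} is a family $\lambda=(\lambda_h)$ of functions $\bbZ/r\to\bbZ$, indexed by half-edges, such that $\sum_i\lambda_h(i)$ is the same for the three $h\in v$.
This sum is the \emph{level} of $\lambda$ at $v$.
Weights form a lattice $\Pi$.
The exponent of a Laurent monomial $x^p$ is a family of functions $p_v:I_v\to\bbZ$, and its weight is the family of marginals
\[ \lambda_h(i)=\sum_{a\in I_v,\ a_h=i}p_v(a) \qquad (h\in v). \]
The three monomials $P_{v,j}$ have the same weight, so $R=\bigoplus_{\lambda\in\Pi}R_\lambda$.

A weight is \emph{matched} if
\[ \lambda_{\bar h}(1-i)=\lambda_h(i) \qquad \text{for all } h \text{ and } i. \]
Let $\Lambda\subset\Pi$ be the lattice of matched weights of level zero, which has rank $(3g-3)(r-1)$.
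Let $\kappa$ be the matched weight all of whose values are $2$.
It has level $2r$.
We define
\[ B_m=\bigoplus_{\lambda\in m\kappa+\Lambda}R_\lambda, \qquad X=X(\Gamma,e)=\Proj\bigoplus_{m\geq0}B_m. \]
Thus $X$ is the GIT quotient of $Y$ by the torus $H=\Hom(\Pi/\Lambda,\bbC^*)$ for the character $\kappa$.
It is normal and projective, and the torus $T=\Hom(\Lambda,\bbC^*)$ acts on it.

A \emph{flow} is a family $f=(f_h)$ in $\bbZ/r$ with $f_h+f_{\bar h}=0$ and $\sum_{h\in v}f_h=0$.
The group $F$ of flows acts on $R$ by $x_{v,a}\mapsto x_{v,a+f}$.
This translates each function $\lambda_h$ by $f_h$, hence fixes $\kappa$ and preserves $\Lambda$.
So the reductive group $T\rtimes F$ acts on $X$.

\begin{lem}
\label{lem_flow}
The group $F$ acts transitively on each $I_v$, and it fixes no nonzero vector of $\Lambda\otimes\bbR$.
\end{lem}

\begin{proof}
The graph $\Gamma\setminus v$ is connected, since otherwise one of its components would be joined to $v$ by a single edge, which would be a bridge.
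Any two half-edges at $v$ therefore lie on a cycle.
This gives flows with values $(1,-1,0)$ and $(0,1,-1)$ at $v$, and transitivity follows.
In particular each $f_h$ takes all values.
An invariant weight thus consists of constant functions, and these vanish if the level is zero.
\end{proof}

\subsection{Combinatorial data associated to the variety}

\subsubsection{Weight spaces}
Let $\lambda\in\Pi\otimes\bbQ$ have level $k$ at $v$.
The function
\begin{equation}
\label{eqn_section}
p_v(a)=\frac{k}{r^2}+\frac1r\sum_{h\in v}\Big(\lambda_h(a_h)-\frac kr\Big)
\end{equation}
has marginals $(\lambda_h)_{h\in v}$.
Hence the weights of Laurent monomials have finite index in $\Pi$.
It also follows that the functions on $I_v$ with zero marginals form a space of dimension $r^2-(3r-2)$.

For $r=2$ this dimension is zero, so a monomial is determined by its weight.
For $r=3$ it is two, so the Laurent monomials of weight zero are generated by
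\[ z_v:=P_{v,0}/P_{v,1} \qquad\text{and}\qquad P_{v,2}/P_{v,1}=-1-z_v. \]
Dividing a monomial by the $P_{v,j}$ as often as possible, we see that each nonzero weight space has the form
\begin{equation}
\label{eqn_weight}
R_\lambda=x^{\alpha(\lambda)}\prod_vP_{v,1}^{\,n_v(\lambda)}\cdot\big\{\varphi\in\bbC[z_v\mid v\in V] \;\big|\; \deg_{z_v}\varphi\leq n_v(\lambda)\big\}.
\end{equation}
Here $x^{\alpha(\lambda)}$ is a monomial divisible by no $P_{v,j}$.
The exponents $\alpha(\lambda)$ and $n_v(\lambda)$ depend only on $\lambda$, and not on the numbering.
We use \eqref{eqn_weight} for $r=2$ as well, with $n_v=0$ and no variables $z_v$.

\subsubsection{The quotient map}
Let $Y^\circ\subset Y$ be the set of points with at most one vanishing coordinate.
It is smooth, and its complement has codimension two.

\begin{lem}
\label{lem_free}
The kernel of the action of $H$ on $Y$ is finite, and it is the stabilizer of every point of $Y^\circ$.
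All points of $Y^\circ$ are stable.
\end{lem}

\begin{proof}
An element of $H$ is represented by functions $\phi_h:\bbZ/r\to\bbC^*$ such that $\phi_h(i)\phi_{\bar h}(1-i)$ does not depend on $i$.
It multiplies $x_{w,a}$ by $\Phi_w(a)=\prod_{h\in w}\phi_h(a_h)$.

Suppose that $\Phi_w=1$.
Comparing $a$ with $a+(1,-1,0)$ and $a+(0,1,-1)$ shows that $\phi_h(i+1)/\phi_h(i)$ is independent of $i$ and of $h\in w$.
So $\phi_h(i)=c_h\zeta_w^i$, with $\zeta_w^r=1$ and $\prod_{h\in w}c_h=\zeta_w^{-e_w}$.
If this holds at every vertex, the character of $\Pi$ is determined by the $\zeta_w$.
The kernel is therefore finite.

Now let $y\in Y^\circ$, and choose $v$ such that all coordinates of $y$ at the other vertices are nonzero.
If $\phi$ fixes $y$, then $\Phi_w=1$ for $w\neq v$.
As there are no loops, every $\phi_h$ is then a constant times a character, and so is $\Phi_v$.
Since $\Phi_v$ equals $1$ on at least $r^2-1>r^2/2$ points, it equals $1$ everywhere.

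For stability it remains to write $\kappa$, modulo $\Lambda\otimes\bbQ$, as a combination with positive coefficients of the weights of all the nonzero coordinates of $y$.
After scaling, we need probability measures $p_w$ on the $I_w$ with matched marginals and with the same support as $y$.
If no coordinate vanishes, we take uniform measures.

If $x_{v,b}$ vanishes, let $p_v$ be uniform on $I_v\setminus\{b\}$.
Its marginals satisfy $\lambda_h\geq\frac1{r+1}$.
Define $\lambda_{\bar h}$ for $h\in v$ by matching, let all other $\lambda_h$ be $\frac1r$, and define $p_w$ for $w\neq v$ by \eqref{eqn_section}.
If $j$ edges join $v$ and $w$, then
\[ p_w\geq\frac1{r^2}\Big(1-\frac j{r+1}\Big). \]
This is positive, because $j=3$ occurs only for $g=2$, and then $r=3$.
\end{proof}

By the lemma, $Y^\circ$ is a principal bundle under a torus over a smooth open subset of $X$ whose complement has codimension at least two.
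Each coordinate defines a prime divisor $D_{v,a}$ on $X$.

\subsubsection{The open stratum}
Let $U$ be the complement of all the $D_{v,a}$.
It is affine, and its ring is spanned by the Laurent monomials with weight in $\Lambda$.
Their weights form a sublattice of finite index in $\Lambda$, so $T$ acts with finite kernel.
Choose such monomials $t_i$ whose weights form a basis of this sublattice.
Then
\[ \bbC[U]=\bbC[z_v^{\pm1},(1+z_v)^{-1},t_i^{\pm1}]. \]
For $r=3$, select one variable in each $P_{v,2}$.
After multiplying by powers of $P_{v,2}/P_{v,1}$, we may assume that the $t_i$ do not involve the selected variables.

\subsection{Combinatorial data associated to divisors}

\subsubsection{Anticanonical divisor and automorphisms}
Let $s$ be the product of all the variables if $r=2$, and let $s=\prod_vP_{v,0}P_{v,1}$ if $r=3$.
In both cases $s$ has weight $\kappa$.
Set
\[ \Omega=\bigwedge_v\frac{dz_v}{z_v}\wedge\bigwedge_i\frac{dt_i}{t_i}. \]

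\begin{lem}
\label{lem_fano}
We have $\dv(\Omega)=-\dv(s)$ on $X$.
The variety $X$ is Fano, and $H^0(X,-mK_X)=B_m$.
\end{lem}

\begin{proof}
By the residue formula, $K_Y$ is generated by $s\bigwedge dx/x$, where $x$ runs over the variables that were not selected.
These variables are coordinates on a torus birational to $Y$.
The group $H$ acts on this torus by translations, and the $z_v$ and $t_i$ form a basis of the invariant characters.
Contracting $\bigwedge dx/x$ with a basis of the Lie algebra of $H$ thus gives a nonzero multiple of the pullback of $\Omega$.
The first claim now follows from Lemma~\ref{lem_free}.
Hence $-K_X$ is the ample $\bbQ$-Cartier class defined by $\kappa$, and its section ring is as stated.

The pair $(X,\dv(s))$ is crepant birational to a toric pair, so it is log canonical.
For $r=3$ we average over the numberings of the $P_{v,j}$.
In both cases we get a log canonical pair whose boundary is $\bbQ$-Cartier with support $X\setminus U$.
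Since $U$ is smooth, $X$ is klt.
\end{proof}

\begin{lem}
\label{lem_aut}
The group $\Aut^0(X)$ is the image of $T$.
\end{lem}

\begin{proof}
The sections of $\cO(D_{v,a})$ are spanned by the monomials whose weight differs from that of $x_{v,a}$ by some $\mu\in\Lambda$.
Such a monomial has level zero at every $w\neq v$, so it involves no variable at $w$.
Then $\mu_h=0$ for $h\notin v$, and $\mu=0$ by matching.
It follows that $h^0(D_{v,a})=1$.

The group $\Aut^0(X)$ is connected and linear, so it preserves linear equivalence classes.
It therefore preserves each $D_{v,a}$ and acts on $U$.
By Rosenlicht's lemma it multiplies each unit of $\bbC[U]$ by a character.
Applying this to $z_v$ and $1+z_v$ shows that $z_v$ is fixed.
So the group only rescales the $t_i$, as $T$ does.
\end{proof}

\subsubsection{Duistermaat-Heckman measure and barycenter}
Let $N_m=\dim B_m$, where $m$ is sufficiently divisible from now on.
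The Duistermaat-Heckman measure of $X$ is the limit of the probability measures
\[ \frac1{N_m}\sum_{\lambda\in m\kappa+\Lambda}(\dim R_\lambda)\,\delta_{\lambda/m}. \]
Since $T$ acts with finite kernel, it is absolutely continuous on $\kappa+\Lambda\otimes\bbR$, see \cite{Oko96}.
It is $F$-invariant, so its barycenter is $\kappa$ by Lemma~\ref{lem_flow}.
We need a finer form of this fact, for the exponents in \eqref{eqn_weight}.
Set
\[ \bar\alpha_v=\frac1{mN_m}\sum_\lambda(\dim R_\lambda)\,\alpha_v(\lambda), \qquad
\bar n_v=\frac1{mN_m}\sum_\lambda(\dim R_\lambda)\,n_v(\lambda), \]
where $\lambda$ runs over the weights of $B_m$.

\begin{lem}
\label{lem_bar}
The function $\bar\alpha_v$ is constant on $I_v$.
If $r=2$, then $\bar\alpha_v=1$.
If $r=3$, then $3\bar\alpha_v+\bar n_v=2$, and there is an $\epsilon\in(0,1)$ such that $\bar\alpha_v\geq2\epsilon$ for all $v$ and all large $m$.
\end{lem}

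\begin{proof}
The group $F$ permutes the weight spaces of $B_m$, and $\lambda\mapsto\alpha(\lambda)$ is equivariant.
So $\bar\alpha_v$ is invariant, hence constant by Lemma~\ref{lem_flow}.
Comparing levels in \eqref{eqn_weight} gives $r^2\bar\alpha_v+3\bar n_v=2r$, which proves both equalities.

Let $r=3$ and $h\in v$.
The marginals of $P_{v,1}$ are constant, so
\[ \sum_{a\in I_v}\alpha_v(\lambda)(a)\geq|\lambda_h(0)-\lambda_h(1)|. \]
Thus $\liminf_m9\bar\alpha_v$ is at least the integral of $|\lambda_h(0)-\lambda_h(1)|$ for the Duistermaat-Heckman measure.
This integral is positive by absolute continuity.
\end{proof}

\subsection{K-polystability}

Let $\nu$ be the valuation of a prime divisor over $X$, with log discrepancy $A_X(\nu)$.
For $\sigma\in B_m$, let $\nu(\sigma)$ be the value of $\nu$ on the divisor of $\sigma$.
Following \cite{BJ20}, set
\[ S_m(\nu)=\frac1{mN_m}\sum_j\nu(\sigma_j), \qquad S(\nu)=\lim_mS_m(\nu), \]
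where $(\sigma_j)$ is any basis of $B_m$ adapted to the filtration by $\nu$.
We use Zhuang's criterion \cite[Corollary~4.14]{Zhu21}: if a reductive group acts on a Fano variety, and $A_X(\nu)>S(\nu)$ for every invariant prime divisor over it, then the variety is K-polystable.

\begin{proof}[Proof of Theorem~\ref{thm_graph}]
By Lemmas~\ref{lem_fano} and~\ref{lem_aut}, it remains to check the criterion for $T\rtimes F$.
Let $\nu$ be invariant.
If $r=3$, choose the numbering of the $P_{v,j}$ so that $\nu(z_v)\geq0$ for all $v$.

Let $\bbA$ be the affine space with coordinates $z_v$, which is a point if $r=2$.
Let $W$ be the product of $\bbA$ with one copy of $\bbP^1$ for each $t_i$, and let $\partial\subset W$ be the sum of the divisors $t_i=0$ and $t_i=\infty$.
Then $W$ is birational to $X$, and $\nu$ has a center on $W$.
Write $\rho=A_{(W,\partial)}(\nu)\geq0$.

We first show that $\rho>0$.
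The exponent of the monomial $\prod_{f\in F}f\cdot t_i$ is constant on each $I_v$ and has level zero, so this monomial is $1$.
By invariance, $\nu(t_i)=0$ for all $i$.
But a log canonical place of the simple normal crossing pair $(W,\partial)$ has its center in $\partial$, so $\nu$ is not one of them.

Set $s'=s/\prod_vz_v$, which is $s$ if $r=2$ and $\prod_vP_{v,1}^2$ if $r=3$.
Computing the order of $\Omega$ along $\nu$ on $X$ and on $W$ gives $A_X(\nu)-\nu(s)=\rho-\sum_v\nu(z_v)$, that is,
\begin{equation}
\label{eqn_A}
A_X(\nu)=\nu(s')+\rho.
\end{equation}
As $\nu$ is $T$-invariant, adapted bases of the spaces $R_\lambda$ together form an adapted basis of $B_m$.
If $r=2$, Lemma~\ref{lem_bar} gives $S_m(\nu)=\nu(s')$, and we are done.

Let $r=3$.
Fix a closed point $\xi$ in the center of $\nu$ on $\bbA$.
Assign positive integer degrees to the coordinates $z_v-\xi_v$, in such a way that distinct monomials with all exponents at most $2m$ have distinct degrees.
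Each space of polynomials in \eqref{eqn_weight} now has two filtrations: one by $\nu$, and one by the degree of the lowest term at $\xi$.
As in \cite{AZ22}, we choose a basis $(\varphi_{\lambda,j})_j$ adapted to both.
The space is invariant under translations.
So the lowest terms of this basis are, up to scalars, all the monomials in the $z_v-\xi_v$ with exponents in $\prod_v[0,n_v(\lambda)]$, each occurring once.

By Lemma~\ref{lem_bar}, the monomial factors in \eqref{eqn_weight} contribute to $S_m(\nu)$ the value of $\nu$ on the formal product
\[ \prod_v(P_{v,0}P_{v,1}P_{v,2})^{\bar\alpha_v}P_{v,1}^{\bar n_v}=s'\prod_v\big(-z_v(1+z_v)\big)^{\bar\alpha_v}. \]
Hence $S_m(\nu)=\nu(s')+\nu(\Delta_m)$, where $\Delta_m$ is the effective $\bbQ$-divisor on $\bbA$ given by
\[ \Delta_m=\sum_v\bar\alpha_v\dv\big(z_v(1+z_v)\big)+\frac1{mN_m}\sum_{\lambda,j}\dv(\varphi_{\lambda,j}). \]

Rescaling the coordinates at $\xi$ according to their degrees degenerates each polynomial to its lowest term.
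The limit of $\Delta_m$ is supported on the coordinate hyperplanes through $\xi$.
The average of the integers in $[0,n_v]$ is $n_v/2$, and $z_v(1+z_v)$ has simple roots.
So for large $m$ the coefficient of $\{z_v=\xi_v\}$ in the limit is at most
\[ \bar\alpha_v+\frac{\bar n_v}2=1-\frac{\bar\alpha_v}2\leq1-\epsilon. \]
By lower semicontinuity of the log canonical threshold, $(\bbA,(1-\epsilon)^{-1}\Delta_m)$ is log canonical near $\xi$.
Then the product pair $(W,\partial+(1-\epsilon)^{-1}\Delta_m)$ is log canonical over a neighborhood of $\xi$.
This gives $\nu(\Delta_m)\leq(1-\epsilon)\rho$.
With \eqref{eqn_A}, we conclude that
\[ A_X(\nu)-S(\nu)\geq\epsilon\rho>0. \qedhere \]
\end{proof}

\section{Moduli of bundles over a degenerating curve}
\label{sec_moduli}

\subsection{Description of the family}

Let $\cO$ be the local ring of a smooth complex curve at a closed point, with uniformizer $\tau$ and fraction field $K$.
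Consider a stable curve of genus $g$ over $\cO$.
We assume that its generic fiber $C$ is smooth, and that its special fiber is a bridgeless graph curve with dual graph $\Gamma$.
We freely replace $K$ by finite extensions.

The family is then the coarse space of a balanced twisted curve $\fC$ with stabilizer $\mu_r$ at every node \cite{Ols07,Chi08}.
Near a node, $\fC$ has the form $[\{uw=\tau^n\}/\mu_r]$, with action $(u,w)\mapsto(\zeta u,\zeta^{-1}w)$.
Each component $\fC_v$ of the special fiber is a projective line with three orbifold points $y_h$ of order $r$, indexed by $h\in v$.

The group $J$ of $r$-torsion line bundles on $\fC$, rigidified along a section, is finite étale of order $r^{2g}$ \cite{Chi08}.
We may assume that it is constant.
An element of $J$ restricts on $\fC_v$ to the line bundle of a divisor $\sum f_hy_h$ of degree zero, and the $f_h$ modulo $r$ form a flow.
The kernel of $J\to F$ is $H^1(\Gamma,\mu_r)$.
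Both this kernel and $F$ have order $r^g$, so $J\to F$ is onto.

Choose a line bundle $\mathcal{D}$ on $\fC$, of degree $d$ on $C$, whose fiber at each node is the determinant of the regular representation of $\mu_r$.
To obtain one, glue line bundles on the $\fC_v$ with these fibers, extend the result by smoothness of the Picard stack, and twist by a multiple of a section.

Let $\fM$ be the stack over $\cO$ of rank $r$ bundles $E$ on the fibers of $\fC$, with an isomorphism $\det E\simeq\mathcal{D}$, such that \emph{the fiber of $E$ at each node is the regular representation}.
The last condition is open.
The stack $\fM$ is algebraic, and it is smooth over $\cO$ because $H^2$ vanishes on twisted curves.
The regular representation is unchanged by tensoring with a character, so $J$ acts on $\fM$.
This action lifts canonically to the line bundle
\[ \mathcal{L}=\det R\Gamma(\End_0E)^{-1}. \]

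Since $(r-1)(g-1)\geq2$, the bundles that are not stable have codimension at least two, both in the generic fiber $\fM_K$ and in $M_C(r,d)$.
On the stable locus, $\mathcal{L}$ is the pullback of the anticanonical bundle.
Hence
\begin{equation}
\label{eqn_generic}
H^0(\fM_K,\mathcal{L}^m)=H^0\big(M_C(r,d),-mK_{M_C(r,d)}\big).
\end{equation}

\subsection{Combinatorial data associated to the special fiber}

\subsubsection{One component}
Let $\fP_v$ be the stack of bundles on $\fC_v$ with determinant $\mathcal{D}|_{\fC_v}$ and with the regular representation at the three orbifold points.
For such a bundle and $a\in\bbZ^3$, let $E^{(a)}$ be the direct image on $\bbP^1$ of $E(-\sum a_hy_h)$.
It has degree $e_v-\sum a_h$, where
\[ e_v:=\deg\mathcal{D}|_{\fC_v}-\tfrac32(r-1). \]
These are the integers $e$ that we use from now on.
They satisfy
\begin{equation}
\label{eqn_sum}
\sum_ve_v=d-(3g-3)(r-1)\equiv d+(3g-3) \pmod r.
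\end{equation}

Raising $a_h$ from $i$ to $i+1$ replaces $E^{(a)}$ by a subsheaf of colength one.
The quotient defines a line bundle $\ell_{h,i}$ on $\fP_v$.
If $u$ is the orbifold coordinate at $y_h$, then $\ell_{h,i}$ is the eigenline of $E|_{y_h}$ whose vectors become invariant after multiplication by $u^i$.

Fix $c\in\bbZ^3$ with $\sum c_h=e_v$.
The above subsheaves define complete flags in three fibers of $E^{(c)}$.
By the usual correspondence between orbifold and parabolic bundles, this identifies $\fP_v$ with the stack of quasi-parabolic $\SL_r$-bundles on $\bbP^1$ with three complete flags.
In particular $\fP_v$ is smooth and connected.

\subsubsection{Gluing}
The group $\mu_r$ acts by inverse characters on the two branches at a node.
To glue along the edge $\{h,\bar h\}$ is therefore to choose isomorphisms $\ell_{h,i}\simeq\ell_{\bar h,-i}$ for $i\in\bbZ/r$, whose product is prescribed by $\mathcal{D}$.
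So the special fiber $\fM_0$ is a principal bundle over $\prod_v\fP_v$.
Its structure group is a product of maximal tori of $\SL_r$, one for each edge.
The associated line bundles are generated by the
\begin{equation}
\label{eqn_glue}
\ell_{h,i}\otimes\ell_{\bar h,-i}^{-1}.
\end{equation}
In particular $\fM_0$ is irreducible.

\subsection{Combinatorial data associated to divisors}

\subsubsection{Picard group and section rings}
Let $\Theta_a=\det R\Gamma(E^{(a)})^{-1}$.
Raising $a_h$ from $i$ to $i+1$ tensors $\Theta_a$ with $\ell_{h,i}$.
Let $\delta_i$ be the indicator function of $i\in\bbZ/r$.
We need two known results on quasi-parabolic bundles, which we transport to $\fP_v$ through $E^{(c)}$.

\begin{enumerate}
\item By \cite{Pau96,LS97}, the assignment $\Theta_a\mapsto(\delta_{a_h})_{h\in v}$ identifies $\Pic(\fP_v)$ with the triples $(\lambda_h)_{h\in v}$ of functions $\bbZ/r\to\bbZ$ with a common sum $k$.
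If all values are nonnegative, the sections form the space of conformal blocks of $\mathfrak{sl}_r$ on $\bbP^1$ at level $k$, for the three weights with affine Dynkin labels $i\mapsto\lambda_h(i+c_h)$.
Otherwise the line bundle has negative degree on a covering family of projective lines, and has no sections.

\item The Cox ring of $\fP_v$, with this grading, is $R_v$.
For $r=2$ it is the polynomial ring on the four blocks of level one \cite{SX10,Man18}.
For $r=3$ it is generated by the nine blocks of level one, with one cubic relation \cite{Man13}.
Taking $e_v=0$ and rescaling the generators, this relation reads
\[ x_{000}x_{111}x_{222}+x_{120}x_{201}x_{012}+x_{210}x_{021}x_{102}=0. \]
\end{enumerate}

Thus $\Pi=\prod_v\Pic(\fP_v)$, and $\ell_{h,i}$ has class $\delta_{i+1}-\delta_i$ at $h$.
The line bundle \eqref{eqn_glue} has class $\delta_{i+1}-\delta_i$ at $h$ and $\delta_{-i}-\delta_{1-i}$ at $\bar h$.
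These classes are matched and generate $\Lambda$.
So the structure group of $\fM_0\to\prod_v\fP_v$ is $T$.

The invariant endomorphisms of $E$ at a node are diagonal, and they form a trivial bundle on $\fM_0$.
By the normalization sequence, $\mathcal{L}|_{\fM_0}$ is therefore the pullback of the anticanonical bundle of $\prod_v\fP_v$.
On each factor, this bundle has level $2r$, and its weight at each marked point is the sum of the positive roots.
All its affine Dynkin labels are then $2$, so its class is $\kappa$.
Decomposing sections under $T$, we obtain an isomorphism of graded rings
\begin{equation}
\label{eqn_special}
\bigoplus_mH^0(\fM_0,\mathcal{L}^m)\simeq\bigoplus_mB_m.
\end{equation}
Tensoring by an element of $J$ permutes cyclically the eigenlines at each node, according to its flow.
So the action of $J$ on $X(\Gamma,e)$ normalizes $T$, and $J$ acts on $\Lambda$ through the surjection $J\to F$.

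\subsubsection{Flatness}

\begin{lem}
\label{lem_dim}
We have $\dim_\bbC B_m=\dim_KH^0(\fM_K,\mathcal{L}^m)$ for all $m\geq0$.
\end{lem}

\begin{proof}
Set $k=2rm$.
By \cite[\S9]{BL94}, the right hand side is the dimension of the space of conformal blocks of genus $g$ and level $k$ with one marked point of weight $k\varpi_{\pm d}$.
Here the fundamental weights are indexed modulo $r$, with $\varpi_0=0$, and the sign does not affect the dimension.
Fusion with this weight rotates affine Dynkin labels by $d$ steps.

By the factorization rules \cite{TUY89}, this dimension is a sum of products of three-point dimensions, one factor for each vertex of $\Gamma$.
The sum runs over the labelings $(\mu_h)$ of the half-edges by dominant weights of level $k$ such that $\mu_{\bar h}(-i)=\mu_h(i)$ on all edges but one, and $\mu_{\bar h}(-i)=\mu_h(i-d)$ on the last.

The graph is connected and has $3g-3$ edges.
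By \eqref{eqn_sum}, we can therefore choose the integers $c_h$ so that $c_h+c_{\bar h}\equiv1$ on all edges but the last, where $c_h+c_{\bar h}\equiv1+d$.
Put $\mu_h(i)=\lambda_h(i+c_h)$.
The conditions on $\mu$ then say exactly that $\lambda$ is matched.
So the sum equals $\sum_{\lambda\in m\kappa+\Lambda}\dim R_\lambda$.
\end{proof}

In geometric terms, this gives the following.

\begin{prop}
\label{prop_family}
There is a $\bbQ$-Gorenstein family of Fano varieties $\mathcal{X}\to\Spec\cO$ with generic fiber $M_C(r,d)$ and special fiber $X(\Gamma,e)$.
The group $J$ acts on $\mathcal{X}$ over $\cO$, and it centralizes no nontrivial one-parameter subgroup of $\Aut(X(\Gamma,e))$.
\end{prop}

\begin{proof}
The $\cO$-module $\mathcal{B}_m=H^0(\fM,\mathcal{L}^m)$ is torsion-free.
By \eqref{eqn_special}, restriction gives an injection $\mathcal{B}_m/\tau\mathcal{B}_m\to B_m$.

Choose a quasi-compact open substack that meets $\fM_0$ and contains the stable locus of $\fM_K$.
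Its complement has codimension at least two, so $\mathcal{B}_m$ can be computed on it.
There, taking sections commutes with flat base change to $K$ and to the completion $\widehat{\cO}$.
Over $\widehat{\cO}$ the substack remains integral, so no nonzero section vanishes to infinite order along the special fiber.
Thus $\mathcal{B}_m\otimes\widehat{\cO}$ is separated and has a finite dimensional reduction.
It is therefore finitely generated, and so is $\mathcal{B}_m$ by faithful flatness.

Hence $\mathcal{B}_m$ is free of rank $\dim_KH^0(\fM_K,\mathcal{L}^m)$.
Lemma~\ref{lem_dim} now shows that $\mathcal{B}_m/\tau\mathcal{B}_m=B_m$.
By Nakayama's lemma the algebra $\bigoplus_m\mathcal{B}_m$ is finitely generated.
Let $\mathcal{X}$ be its $\Proj$.
It is flat over $\cO$ and carries an action of $J$.
Its fibers are identified by \eqref{eqn_generic} and \eqref{eqn_special}.

The fibers are normal, so $\mathcal{X}$ is normal.
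The class $-K_{\mathcal{X}}$ agrees with the polarization on the generic fiber.
The special fiber is a prime principal divisor, so the two classes agree on $\mathcal{X}$.
The special fiber is klt, hence so is the generic fiber by inversion of adjunction.
The last assertion follows from Lemmas~\ref{lem_aut} and~\ref{lem_flow}.
\end{proof}

\subsection{Existence of Kähler-Einstein metrics}

We use the following general results on Fano varieties in characteristic zero.

\begin{enumerate}
\item[(a)] K-semistability \cite{BLX22,Xu20} and K-stability \cite{BL22,LXZ22} are Zariski open in $\bbQ$-Gorenstein families.

\item[(b)] K-polystability can be tested on the test configurations that are equivariant for a given reductive group \cite[Theorem~1.1]{Zhu21}.

\item[(c)] On a K-semistable variety, a normal test configuration with zero Donaldson-Futaki invariant is special \cite{LX14}, and its central fiber is K-semistable \cite[Lemma~3.1]{LWX21}.

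\item[(d)] Consider a $\bbQ$-Gorenstein family of K-semistable varieties over $\cO$.
A special test configuration of the generic fiber with K-semistable central fiber extends uniquely to a $\bbC^*$-equivariant $\bbQ$-Gorenstein family of K-semistable varieties over $\bbA^1_\cO$.
This is the $\Theta$-reductivity theorem of \cite{ABHX20}.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm_subvar}]
Choose a curve in the closure of $Z$ that meets $Z$ and passes through a bridgeless graph curve.
After a finite cover it provides a family over $\cO$ as above.
By (a), it suffices to show that the geometric generic fiber $M$ of $\mathcal{X}$ is K-stable.
It is K-semistable by Theorem~\ref{thm_graph} and (a).

Consider a normal $J$-equivariant test configuration of $M$ with zero Donaldson-Futaki invariant.
After a finite base change, which does not alter the special fiber, it is defined over $K$.
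By (c) and (d) it extends over $\bbA^1_\cO$, and by uniqueness the action of $J$ extends with it.

Over the closed point of $\Spec\cO$ we get a $J$-equivariant special test configuration of $X(\Gamma,e)$.
Its central fiber is K-semistable, so its Donaldson-Futaki invariant vanishes.
By Theorem~\ref{thm_graph}, it is the product configuration of a one-parameter subgroup of the torus $\Aut^0(X(\Gamma,e))$.
Such a subgroup is determined by the filtration it induces on the section ring, so it is centralized by $J$.
By Proposition~\ref{prop_family} it is trivial.

The weights of $\bbC^*$ on the plurianticanonical sections of the central fibers are constant over $\Spec\cO$.
So the test configuration of $M$ is trivial as well.
By (b), $M$ is K-polystable.

It remains to recall why $\Aut(M)$ is finite, an argument due to Hitchin \cite{Hit87}.
A vector field on the stable locus is a function of degree one on its cotangent bundle.
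Since $(r,g)\neq(2,2)$, the complement of this cotangent bundle in the moduli space of Higgs bundles has codimension at least two \cite[Theorem~II.6]{Fal93}.
The function therefore extends, and it factors through the Hitchin map, which is proper with connected fibers.
The components of this map have degree at least two, so the function is zero.
A K-polystable variety with finite automorphism group is K-stable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main} and Corollary~\ref{cor_hyp}]
Take a trivalent tree with $g+1$ leaves.
Form the corresponding tree of projective lines, with two marked points on each leaf component.
Its admissible double cover, branched at the $2g+2$ marked points, is a limit of smooth hyperelliptic curves of genus $g$.
The stable model of this cover has rational components.
Its dual graph consists of two copies of the tree, joined along their terminal edges.
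This graph is trivalent, and every edge lies on a cycle.

Theorem~\ref{thm_subvar} thus applies to the hyperelliptic locus and to $\mathcal{M}_g$.
When $r$ does not divide $d$, the Kähler-Einstein metric is provided by \cite{CDS15,Tia15}.
Finally, by Desale and Ramanan \cite{DR76}, the variety of $(g-2)$-planes in a smooth intersection of two quadrics in $\bbP^{2g+1}$ is $M_C(2,1)$, where $C$ is the double cover of the pencil branched at its singular members.
\end{proof}

\begin{thebibliography}{ABHX20}

\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang, K-stability of Fano varieties via admissible flags, \emph{Forum Math. Pi} 10 (2022).

\bibitem[ABHX20]{ABHX20} J.~Alper, H.~Blum, D.~Halpern-Leistner and C.~Xu, Reductivity of the automorphism group of K-polystable Fano varieties, \emph{Invent. Math.} 222 (2020).

\bibitem[AGP06]{AGP06} C.~Arezzo, A.~Ghigi and G.~P.~Pirola, Symmetries, quotients and Kähler-Einstein metrics, \emph{J. Reine Angew. Math.} 591 (2006).

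\bibitem[BL94]{BL94} A.~Beauville and Y.~Laszlo, Conformal blocks and generalized theta functions, \emph{Comm. Math. Phys.} 164 (1994).

\bibitem[BGM22]{BGM22} P.~Belmans, S.~Galkin and S.~Mukhopadhyay, Graph potentials and symplectic geometry of moduli spaces of vector bundles, preprint (2022).

\bibitem[BB13]{BB13} R.~Berman and B.~Berndtsson, Real Monge-Ampère equations and Kähler-Ricci solitons on toric log Fano varieties, \emph{Ann. Fac. Sci. Toulouse Math.} 22 (2013).

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, Thresholds, valuations, and K-stability, \emph{Adv. Math.} 365 (2020).

\bibitem[BL22]{BL22} H.~Blum and Y.~Liu, Openness of uniform K-stability in families of $\bbQ$-Fano varieties, \emph{Ann. Sci. Éc. Norm. Supér.} 55 (2022).

\bibitem[BLX22]{BLX22} H.~Blum, Y.~Liu and C.~Xu, Openness of K-semistability for Fano varieties, \emph{Duke Math. J.} 171 (2022).

\bibitem[CDS15]{CDS15} X.~Chen, S.~Donaldson and S.~Sun, Kähler-Einstein metrics on Fano manifolds I--III, \emph{J. Amer. Math. Soc.} 28 (2015).

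\bibitem[Chi08]{Chi08} A.~Chiodo, Stable twisted curves and their $r$-spin structures, \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem[Del19]{Del19} T.~Delcroix, Examples of K-unstable Fano manifolds, arXiv preprint (2019).

\bibitem[Del20]{Del20} T.~Delcroix, K-stability of Fano spherical varieties, \emph{Ann. Sci. Éc. Norm. Supér.} 53 (2020).

\bibitem[DR76]{DR76} U.~V.~Desale and S.~Ramanan, Classification of vector bundles of rank 2 on hyperelliptic curves, \emph{Invent. Math.} 38 (1976).

\bibitem[DN89]{DN89} J.-M.~Drezet and M.~S.~Narasimhan, Groupe de Picard des variétés de modules de fibrés semi-stables sur les courbes algébriques, \emph{Invent. Math.} 97 (1989).

\bibitem[Fal93]{Fal93} G.~Faltings, Stable $G$-bundles and projective connections, \emph{J. Algebraic Geom.} 2 (1993).

\bibitem[Hit87]{Hit87} N.~Hitchin, Stable bundles and integrable systems, \emph{Duke Math. J.} 54 (1987).

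\bibitem[HJ00]{HJ00} J.~Hurtubise and L.~Jeffrey, Representations with weighted frames and framed parabolic bundles, \emph{Canad. J. Math.} 52 (2000).

\bibitem[Hwa00]{Hwa00} J.-M.~Hwang, Tangent vectors to Hecke curves on the moduli space of rank 2 bundles over an algebraic curve, \emph{Duke Math. J.} 101 (2000).

\bibitem[JW92]{JW92} L.~Jeffrey and J.~Weitsman, Bohr-Sommerfeld orbits in the moduli space of flat connections and the Verlinde dimension formula, \emph{Comm. Math. Phys.} 150 (1992).

\bibitem[LS97]{LS97} Y.~Laszlo and C.~Sorger, The line bundles on the moduli of parabolic $G$-bundles over curves and their sections, \emph{Ann. Sci. Éc. Norm. Supér.} 30 (1997).

\bibitem[LWX21]{LWX21} C.~Li, X.~Wang and C.~Xu, Algebraicity of the metric tangent cones and equivariant K-stability, \emph{J. Amer. Math. Soc.} 34 (2021).

\bibitem[LX14]{LX14} C.~Li and C.~Xu, Special test configuration and K-stability of Fano varieties, \emph{Ann. of Math.} 180 (2014).

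\bibitem[LXZ22]{LXZ22} Y.~Liu, C.~Xu and Z.~Zhuang, Finite generation for valuations computing stability thresholds and applications to K-stability, \emph{Ann. of Math.} 196 (2022).

\bibitem[Man13]{Man13} C.~Manon, The algebra of $\SL_3(\bbC)$ conformal blocks, \emph{Transform. Groups} 18 (2013).

\bibitem[Man18]{Man18} C.~Manon, The algebra of conformal blocks, \emph{J. Eur. Math. Soc.} 20 (2018).

\bibitem[Oko96]{Oko96} A.~Okounkov, Brunn-Minkowski inequality for multiplicities, \emph{Invent. Math.} 125 (1996).

\bibitem[Ols07]{Ols07} M.~Olsson, (Log) twisted curves, \emph{Compos. Math.} 143 (2007).

\bibitem[Pau96]{Pau96} C.~Pauly, Espaces de modules de fibrés paraboliques et blocs conformes, \emph{Duke Math. J.} 84 (1996).

\bibitem[Sol13]{Sol13} P.~Solis, A complete degeneration of the moduli of $G$-bundles on a curve, preprint (2013).

\bibitem[SX10]{SX10} B.~Sturmfels and Z.~Xu, Sagbi bases of Cox-Nagata rings, \emph{J. Eur. Math. Soc.} 12 (2010).

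\bibitem[Tia15]{Tia15} G.~Tian, K-stability and Kähler-Einstein metrics, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem[TUY89]{TUY89} A.~Tsuchiya, K.~Ueno and Y.~Yamada, Conformal field theory on universal family of stable curves with gauge symmetries, \emph{Adv. Stud. Pure Math.} 19 (1989).

\bibitem[Xu20]{Xu20} C.~Xu, A minimizing valuation is quasi-monomial, \emph{Ann. of Math.} 191 (2020).

\bibitem[Xu21]{Xu21} C.~Xu, K-stability of Fano varieties: an algebro-geometric approach, \emph{EMS Surv. Math. Sci.} 8 (2021).

\bibitem[Zha24]{Zha24} J.~Zhao, K-stability of Thaddeus' moduli of stable bundle pairs on genus two curves, preprint (2024).

\bibitem[Zhu21]{Zhu21} Z.~Zhuang, Optimal destabilizing centers and equivariant K-stability, \emph{Invent. Math.} 226 (2021).

\end{thebibliography}

\end{document}
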